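\documentclass[10pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
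\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bmm}{\mathbf{m}}
\newcommand{\bTh}{\boldsymbol{\Theta}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Gys}{\mathrm{Gys}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\Alb}{\mathrm{Alb}}
\newcommand{\hgt}{\mathrm{ht}}

\title{Motivic Eisenstein classes on Picard modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct motivic cohomology classes that realize holomorphic Eisenstein classes in the middle cohomology of Picard modular varieties of any dimension, for conjugate self-dual tempered inducing data. If the associated $L$-function has root number $+1$ and vanishes at the center, all of these Eisenstein classes are motivic. For surfaces, root number $+1$ is enough. This gives cases of Beilinson's Hodge conjecture that polylogarithms do not reach.
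\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Siegel units and Beilinson's Eisenstein symbols \cite{Be} show that holomorphic Eisenstein series on modular curves come from motivic cohomology. This fact underlies Kato's Euler system \cite{Ka} and most of its descendants, and it is a basic problem to extend it to other Shimura varieties.

The polylogarithm of an abelian scheme of relative dimension $g$ supplies motivic classes of degree $2g-1$ \cite{Ki}. For Siegel varieties, Shah \cite{Sh} has put the distribution relations of their \'etale realizations into the adelic form that Euler systems require. The classes of holomorphic Eisenstein series, however, lie in the middle degree. On Hilbert modular varieties they can be recovered from the polylogarithm by means of the action of units \cite{Gr}, but no such link is known for other groups. For instance, Faltings' class on the Siegel threefold \cite{Fa}, which is the input for the Euler system of \cite{SS}, is not known to be motivic. On a Picard modular variety of dimension $n$ we have $g=n+1$, so the polylogarithmic classes vanish in Betti cohomology for reasons of degree.

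In this paper we construct motivic Eisenstein classes on Picard modular varieties by a different method. To our knowledge, it is the first general construction of motivic lifts of holomorphic Eisenstein classes for groups that are not forms of $\mathrm{GL}_2$.

\subsection{Main results}
Let $K\subset\CC$ be an imaginary quadratic field with ring of integers $\cO$ and quadratic character $\epsilon_K$, and let $E=\CC/\cO$. Let $n\geq2$ and $r=n-1$. Let $W$ be a positive definite hermitian space of dimension $r$ over $K$, and let $V$ be the sum of $W$ and a hyperbolic plane. Every hermitian space of signature $(n,1)$ has this form. For a neat congruence subgroup $\Gamma\subset\SU(V)(\QQ)$, let $S$ be the corresponding quotient of the complex $n$-ball and $X$ its toroidal compactification. The boundary of $X$ is a disjoint union of abelian varieties $B_\kappa$ isogenous to $E^r$. All Chow groups have complex coefficients.

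A modular form of weight $n+1$ is an $n$-form on $X$ with logarithmic poles, and its residue is a family $e=(e_\kappa)$ of holomorphic $r$-forms on the $B_\kappa$. Any such family determines cycles $[e_\kappa]\in\CH^r(B_\kappa\times E^r)$ (see \S\ref{sec:gys}). We call $e$ \emph{motivic} if $([e_\kappa])$ is the residue of a class in
\[
\CH^n(S\times E^r,1)=\mathrm{H}^{2n-1}_{\mathcal M}\big(S\times E^r,\QQ(n)\big)\otimes\CC .
\]
In that case $e$ is the residue of a modular form, and this form is the realization of a motivic class (Lemma~\ref{lem:mot}).

As $\Gamma$ varies, the families $e$ form a space $\cI$. It is the sum of the normalized induced representations
\[
I(\chi,\sigma)=\mathrm{Ind}^{\UU(V)(\Ab_f)}\big(\chi_f|\cdot|_K^{1/2}\otimes\sigma_f\big)=\bigotimes\nolimits_p I_p ,
\]
where $\chi$ is a unitary Hecke character of $K$ with $\chi_\infty(z)=(\bar z/|z|)^{n+1}$, and $\sigma$ is an irreducible automorphic representation of $\UU(W)$ that is trivial at infinity. We call $(\chi,\sigma)$ \emph{conjugate self-dual} if $\chi|_{\Ab^\times}=\epsilon_K^{n+1}$, and \emph{tempered} if every $\sigma_p$ is tempered. The second condition is automatic for $n=2$. Let $L(s,\chi,\sigma)$ be the standard $L$-function $L(s,\mathrm{BC}(\sigma)\otimes\chi^{-1})$. In the conjugate self-dual case it has a root number $\varepsilon(\chi,\sigma)=\pm1$.

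\begin{theoremx}[Theorem \ref{thm:main}]\label{thmA}
Let $(\chi,\sigma)$ be conjugate self-dual and tempered.
\begin{enumerate}[(i)]
\item If $\varepsilon(\chi,\sigma)=+1$ and $L(\frac12,\chi,\sigma)=0$, then every element of $I(\chi,\sigma)$ is motivic.
\item Let $\Sigma$ be a non-empty finite set of sufficiently large inert primes with $(-1)^{|\Sigma|}=\varepsilon(\chi,\sigma)$. There are non-zero subrepresentations $I_p^0\subset I_p$ for $p\in\Sigma$ such that every element of $\bigotimes_{p\in\Sigma}I_p^0\otimes\bigotimes_{p\notin\Sigma}I_p$ is motivic.
\end{enumerate}
\end{theoremx}

\begin{theoremx}[Theorem \ref{thm:main}]\label{thmB}
Let $n=2$, and let $(\chi,\sigma)$ be conjugate self-dual with $\varepsilon(\chi,\sigma)=+1$. An element of $I(\chi,\sigma)$ is motivic if and only if it is the residue of a modular form.
\end{theoremx}

These are analogues of the Manin--Drinfeld theorem in Chow groups of codimension $n$. They are cases of Beilinson's Hodge conjecture for varieties over $\overline\QQ$ (see \cite{Ja}). Part (ii) of Theorem~\ref{thmA} gives an infinite-dimensional space of motivic Eisenstein classes for every $K$, every $n$ and every conjugate self-dual tempered pair.

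The hypotheses in part (i) are the natural ones. If $L(\frac12,\chi,\sigma)\neq0$, the Eisenstein series has a pole and some elements of $I(\chi,\sigma)$ are not residues at all; see \cite{Ha} for $n=2$. If the root number is $-1$, Eisenstein cohomology is expected to produce a non-split extension of Hodge structures at a simple central zero \cite{BC}, so the conclusion of (i) should fail. We do not treat pairs that are not conjugate self-dual, or non-trivial coefficient systems, and we say nothing about Faltings' class.

The proof proceeds by contradiction. If a boundary cycle is non-zero in the Chow group, some linear functional detects it. We apply the functional to products of special divisors with divisor classes pulled back from the Albanese variety of $X$. This gives a formal Fourier--Jacobi series $F$ on a \emph{second} Picard modular variety $X'$. The boundary cycles measure the failure of $F$ to be modular, and they assemble into a holomorphic $r$-form $\Theta$ on $X'$. We prove that $F$ converges and has a modular completion $\widehat F$ such that $d\widehat F$ is the product of $\Theta$ with the K\"ahler form. By Stokes' theorem, $\Theta$ is then orthogonal to cusp forms. But $\Theta$ is a theta lift from $\UU(W)$, and under the hypotheses of Theorem~\ref{thmA} its $\sigma$-component is cuspidal.

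Several ingredients are due to others. The holomorphic theta forms of \S\ref{sec:theta} go back to Shimura \cite{Shi}, and the boundary correction to special divisors goes back to Cogdell \cite{Co}. The series $F$ is a version, on the compactification, of Liu's mixed arithmetic theta series \cite{Li2}. Proving convergence of formal Fourier--Jacobi series in order to obtain relations in Chow groups is the strategy of Bruinier and Raum \cite{BR,Ra}. Their series have an extra symmetry that ours lacks, and our argument is different. Among earlier results on the boundary, Wildeshaus \cite{Wi} constructed the interior motive of Picard surfaces with regular coefficients, and Ma \cite{Ma} found rational equivalences between cusps in Baily--Borel compactifications. Neither gives motivic classes in the middle degree.

\section{Picard modular varieties}

In this section we fix coordinates, define the boundary cycles and recall the modularity of special divisors. Let $-D$ be the discriminant of $K$. Put $\delta=i\sqrt D$, $b=\sqrt D/2$, $\be(x)=e^{2\pi ix}$ and $q=\be(\tau)$. Hermitian forms are denoted by $h$ and are linear in the first variable. We write $Q(x)=h(x,x)$.

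\subsection{The Shimura data}\label{sec:data}
Let $\HH=Ke_1\oplus Ke_2$ with $h(x,y)=-\delta^{-1}(x_1\bar y_2-x_2\bar y_1)$. For a positive definite space $W$ of dimension $r$, put $V_W=Ke_1\oplus W\oplus Ke_2$ and $G_W=\SU(V_W)(\QQ)$. The group $G_W$ is perfect and contains $\SU(\HH)(\QQ)=\SL_2(\QQ)$. The negative lines in $V_W\otimes\RR$ are spanned by the vectors $\tau e_1+z+e_2$ with $(\tau,z)$ in
\[
\cD_W=\{(\tau,z)\in\CC\times W_\RR : y:=\operatorname{Im}\tau-bQ(z)>0\}.
\]
The locus $z=0$ is the upper half plane $\fH$. The cusps are the isotropic lines of $V_W$. The stabilizer of the cusp $\infty=Ke_1$ is generated by the unipotent elements
\[
\bn(P,s):(\tau,z)\mapsto\big(\tau+s+\delta h(z,P)+\tfrac{\delta}{2}Q(P),\ z+P\big),\qquad P\in W,\ s\in\QQ,
\]
and the elements $\bmm(t,A)=\mathrm{diag}(t,A,\bar t^{-1})$ with $t\in K^\times$, $A\in\UU(W)(\QQ)$ and $\det A=\bar t/t$. The latter act by $(\tau,z)\mapsto(|t|^2\tau,\bar tAz)$, with Jacobian $\bar t^{\,r+2}$.

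We fix an orthogonal basis of $W$ and write $dz=dz_1\wedge\dots\wedge dz_r$. The group acts on differential forms by $g\eta=(g^{-1})^*\eta$. Let $\Omega^j_W$ be the space of holomorphic $j$-forms on $\cD_W$ that are fixed by some congruence subgroup. For $j\leq r$, it is standard that these forms extend holomorphically to the toroidal compactification. In particular they are closed. For $\eta\in\Omega_W^r$, let $\eta^\perp(\tau)$ be the coefficient of $dz$ in $\eta$ at the point $(\tau,0)$. The restriction of $\eta$ to the boundary component at $\infty$ is $\eta^\perp(\infty)\,dz$. We call $\eta$ \emph{cuspidal} if it restricts to zero on every boundary component.

\subsection{Boundary cycles}\label{sec:gys}
From now on $r=n-1\geq1$, $V=V_W$, $G=G_W$ and $\cD=\cD_W$. Let $\Gamma$, $S$ and $X$ be as in the introduction. Each $g\in G$ gives a chart at the cusp $\kappa=g^{-1}\infty$. In this chart $B_\kappa=W_\RR/\Lambda_g$ for a lattice $\Lambda_g\subset W$, and $B_\kappa$ has local equation $\be(\tau/w_g)=0$ for some $w_g>0$.

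Let $\cI$ be the space of functions $e:G\to\CC$ that are right invariant under some congruence subgroup and satisfy
\begin{equation}\label{eq:I}
e\big(\bn(P,s)\bmm(t,A)g\big)=\bar t^{\,-(n+1)}e(g).
\end{equation}
We identify $e\in\cI^\Gamma$ with the family of forms $e_\kappa=w_g\,e(g)\,dz$, which do not depend on the charts. With this normalization, change of level is compatible with residues of $n$-forms. We view $I(\chi,\sigma)$ as a space of functions on $\UU(V)(\Ab_f)$, by evaluating elements of $\sigma$ at the identity. Restriction to $G$ embeds it in $\cI$.

We call the torsion points of the $B_\kappa$ \emph{cusp points}. Two distinct cusps lie on a common curve $g\fH$, whose image in $X$ is the image of a modular curve. By the Manin--Drinfeld theorem, any two cusp points therefore differ by a torsion element of $\Alb(X)$.

Up to isogeny, $\Alb(X)$ is the product of a power of $E$ and an abelian variety with no non-zero map to $E$. This gives a functorial decomposition $\mathrm{H}^{1,0}(X)=H_E\oplus H'$. Let $dt$ be the standard differential on $E$. The map $f\mapsto f^*dt$ identifies $H_E$ with the subspace of $\mathrm{Hom}(\Alb(X),E)\otimes_\ZZ\CC$ on which $\cO$ acts through its inclusion in $\CC$. For $\alpha\in \mathrm{H}^{1,0}(X)$, let $f_\alpha\in\mathrm{Mor}(X,E)\otimes\CC$ be the element that corresponds to the $H_E$-component of $\alpha$ and vanishes at the cusp points. With $\mathcal P$ the Poincar\'e bundle on $E\times E$, put
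\[
[\alpha]=(f_\alpha\times1)^*\mathcal P\in\CH^1(X\times E),\qquad
[\alpha_1,\dots,\alpha_r]=\prod\nolimits_j\mathrm{pr}_j^*[\alpha_j]\in\CH^r(X\times E^r).
\]
The same definitions apply to the $B_\kappa$. They commute with restriction to $B_\kappa$, with change of level and with the action of $G$. For $\alpha\in H_E$, the cohomology class of $[\alpha]$ is a fixed non-zero multiple of $\alpha\otimes d\bar t$.

The class $[\alpha_1,\dots,\alpha_r]$ is alternating. Indeed, the forms $f^*dt$ with $f:\Alb(X)\to E$ are Zariski dense in $H_E$, so it is enough to see that $[dt,dt]=0$ on $E\times E^2$. An element $a\in\cO$, acting on the first factor, multiplies this class by $a^2$. But its only eigenvalues on $\CH^*(E\times E^2)$ are $1$, $a$, $\bar a$ and $a\bar a$. Hence we may define $[e_\kappa]=[\alpha_1,\dots,\alpha_r]$ whenever $e_\kappa=\alpha_1\wedge\dots\wedge\alpha_r$.

\begin{definition}
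For $e\in\cI^\Gamma$, let $\Gys(e)\in\CH^n(X\times E^r)$ be the sum of the pushforwards of the $[e_\kappa]$.
\end{definition}

This map commutes with pullback to deeper levels, and pullback is injective. We often work in the direct limit over $\Gamma$ without comment.

\begin{lemma}\label{lem:mot}
An element $e\in\cI^\Gamma$ is motivic if and only if $\Gys(e)=0$. In that case there is a class in $\CH^n(S\times E^r,1)$ with Betti realization $\eta\otimes d\bar t_1\cdots d\bar t_r$, where $\eta$ is a modular form with residue $e$.
\end{lemma}

\begin{proof}
The first claim is the localization sequence
\[
\CH^n(S\times E^r,1)\to\bigoplus\nolimits_\kappa\CH^r(B_\kappa\times E^r)\to\CH^n(X\times E^r).
\]
On each factor $E$, pullback by $a\in\cO$ multiplies $[e_\kappa]$ by $\bar a$. We may project a lift of $([e_\kappa])$ to the same eigenspace. Its realization is then $\eta\otimes d\bar t_1\cdots d\bar t_r$ with $\eta\in F^n\mathrm{H}^n(S,\CC)$. So $\eta$ is a logarithmic $n$-form, and its residue is a fixed non-zero multiple of $e$.
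\end{proof}

\subsection{Special divisors}
For a class $Z\in\CH^1(S)$, let $Z^*\in\CH^1(X)$ be its unique extension with $Z^*\cdot B_\kappa^r=0$ for all $\kappa$. It exists because the conormal bundle of $B_\kappa$ is ample. Let $\mathcal L$ be the tautological line bundle and $\lambda=\mathcal L^*$. This is the pullback of the ample class on the Baily--Borel compactification.

For $u\in V$ with $Q(u)>0$, let $\cD_u\subset\cD$ be the divisor of lines orthogonal to $u$. Let $\cS(V)$ be the Schwartz space of $V\otimes\Ab_f$. For $\varphi\in\cS(V)^\Gamma$ and rational $m>0$, the divisor $\sum_{Q(u)=m}\varphi(u)\cD_u$ descends to a divisor $Z(m,\varphi)$ on $S$. Let $\bar Z(m,\varphi)$ be its closure in $X$.

\begin{theorem}[\cite{Bo,McG}; see also {\cite[Theorem 3.5]{Li1}}]\label{thm:bor}
The series
\[
-\varphi(0)\lambda+\sum\nolimits_{m>0}Z(m,\varphi)^*q^m
\]
is a holomorphic modular form of weight $n+1$ with values in $\CH^1(X)$. It depends $\SL_2(\QQ)$-equivariantly on $\varphi$, for the Weil representation on $\cS(V)$.
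\end{theorem}

The references state this in $\CH^1(S)$, and we have applied the linear map $Z\mapsto Z^*$. In the next lemma, $dx$ is a fixed Haar measure on $K\otimes\Ab_f$.

\begin{lemma}\label{lem:bd}
There is a constant $c\neq0$, independent of $\Gamma$, $m$, $\varphi$ and $g$, such that the coefficient of $B_\kappa$ in $Z(m,\varphi)^*-\bar Z(m,\varphi)$ at the cusp $\kappa=g^{-1}\infty$ is
\[
c\,w_g\,m\sum_{w\in W,\ Q(w)=m}\int(g\varphi)(w+xe_1)\,dx .
\]
\end{lemma}

\begin{proof}
We may assume $g=1$. Among the divisors $\cD_u$ that occur, only those with $u=w+xe_1$ meet a small neighbourhood of the cusp, and their equations are $h(z,w)=-\bar x/\delta$. Averaging over translations, we see that the hermitian form of the divisor $\bar Z(m,\varphi)|_{B_\kappa}$ is a fixed positive multiple of
\[
z\mapsto\sum\nolimits_w|h(z,w)|^2\int\varphi(w+xe_1)\,dx .
\]
The trace of $|h(z,w)|^2$ with respect to $h$ is $Q(w)=m$. The hermitian form of $B_\kappa|_{B_\kappa}$ is $-4bh/w_1$. The intersection number of a divisor on $B_\kappa$ with $(B_\kappa|_{B_\kappa})^{r-1}$ is proportional to its trace, and the formula follows.
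\end{proof}

\section{Theta forms}\label{sec:theta}

In this section we recall the holomorphic forms given by derivatives of theta functions, and we determine how their cycle classes restrict to special divisors. For background on theta functions, see \cite{Mu}.

\subsection{The Weil representation}
Let $U$ be a non-degenerate hermitian space, with the rational symplectic form $\{x,y\}=4b\operatorname{Im}h(x,y)$. Up to isomorphism, there is a unique space $\omega(U)$ with an irreducible family of operators $\rho(x)$, $x\in U$, such that
\[
\rho(x)\rho(y)=\be\big(-\tfrac12\{x,y\}\big)\rho(x+y)
\]
and every vector is fixed by a lattice. It is the space of the finite adelic Weil representation. Orthogonal sums of hermitian spaces correspond to tensor products. We use two models.

First, suppose that $U_\RR$ is given a complex structure and a positive definite hermitian form $H$ with imaginary part $\{\,,\}$. Then $\omega(U)$ is isomorphic, uniquely up to a scalar, to the space of \emph{theta functions}. These are the entire functions on $U_\RR$ that are fixed by some lattice under
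\begin{equation}\label{eq:fock}
(\rho(x)\theta)(\zeta)=\exp\big(-\pi H(\zeta,x)-\tfrac\pi2H(x,x)\big)\,\theta(\zeta+x).
\end{equation}
Every finite jet at the origin is attained by a theta function. If $U$ is positive definite, we always use this model with $H=4bh$.

Second, $\omega(V_W\otimes U)=\cS(U)\otimes\omega(W\otimes U)$, and we view its elements as functions $\phi$ on $U$. Here $\rho(e_2\otimes v)$ is translation by $v$, and $\rho(e_1\otimes v)$ multiplies $\phi(u)$ by $\be(2\operatorname{Re}h(u,v))$. The group $G_W$ acts with $g\rho(x)g^{-1}=\rho(gx)$, and every vector is fixed by a congruence subgroup. The subgroup $\SL_2(\QQ)$ acts on the factor $\cS(U)$ by its usual Weil representation, and
\begin{equation}\label{eq:mixed}
(\bn(P,s)^{-1}\phi)(u)=\be(sQ(u))\,\rho(P\otimes u)\phi(u),\qquad
(\bmm(t,A)^{-1}\phi)(u)=R\,\phi(u/\bar t).
\end{equation}
Here $R$ is an automorphism that \emph{covers} $A^{-1}$, meaning that $R\rho(x)R^{-1}=\rho(A^{-1}x)$. We put
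\[
J:\omega(V_W\otimes U)\to\omega(W\otimes U),\qquad J\phi=\phi(0).
\]
Up to a scalar, $J$ is the only map that is invariant under $\rho(e_1\otimes U)$ and commutes with $\rho(W\otimes U)$. Since $G_W$ is perfect, a map that is $G_W$-equivariant up to scalars is equivariant. We use this without comment.

\subsection{Holomorphic forms}
Let $M$ be a positive definite hermitian line. A point $x\in\cD_W$ defines a complex structure on $(V_W\otimes M)_\RR$, equal to $i$ on $x^\perp\otimes M$ and to $-i$ on $x\otimes M$. This gives a holomorphic map from $\cD_W$ to the Siegel space of $V_W\otimes M$. The Hodge bundle $\mathcal E$ pulls back to $(V_{W,\RR}/\mathcal L)^\vee\oplus\mathcal L$, so $\det\mathcal E$ pulls back to $\mathcal L^2$.

By the transformation law of theta functions, the gradient at the origin is an equivariant map from $\omega(V_W\otimes M)$ to holomorphic sections of $\mathcal E\otimes(\det\mathcal E)^{1/2}$. The cotangent bundle of $\cD_W$ is $(V_{W,\RR}/\mathcal L)^\vee\otimes\mathcal L$. Projecting to the first summand, we therefore get a $G_W$-equivariant map $\alpha_M:\omega(V_W\otimes M)\to\Omega^1_W$.

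Now let $M$ be positive definite of dimension $j\leq r$, with an orthogonal basis $f_1,\dots,f_j$. Put $M_i=Kf_i$ and define
\[
\alpha_M:\omega(V_W\otimes M)\to\Omega^j_W,\qquad \phi_1\otimes\dots\otimes\phi_j\mapsto\alpha_{M_1}(\phi_1)\wedge\dots\wedge\alpha_{M_j}(\phi_j).
\]
Let $\theta_x(\phi)$ be the theta function that represents $\phi$ for the complex structure at $x$, and identify the tangent space at $x$ with $x^\perp$. Up to a non-zero scalar depending only on $x$,
\begin{equation}\label{eq:alpha}
\alpha_M(\phi)_x(v_1,\dots,v_j)=\big(\det(\partial_{v_a\otimes f_i})\,\theta_x(\phi)\big)(0).
\end{equation}
When $j=r$, let $\vartheta:\omega(W\otimes M)\to\CC$ be the functional $\theta\mapsto(\det(\partial_{w_a\otimes f_i})\theta)(0)$, where $w_1,\dots,w_r$ is our basis of $W$. Note that $\vartheta$ is symmetric in $W$ and $M$.

\begin{lemma}\label{lem:alpha}
\begin{enumerate}[(i)]
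\item If $R$ covers an element of $\UU(M)(\QQ)$, then $\alpha_M\circ R=\nu\,\alpha_M$ for a constant $\nu$.
\item If $\dim M=r$, there is a constant $c\neq0$ such that
$\alpha_M(\phi)^\perp=c\sum_{v\in M}\vartheta(\phi(v))\,q^{Q(v)}$.
In particular, $\alpha_M(\phi)^\perp(\infty)=c\,\vartheta(J\phi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $R$ covers $A$. Then $\theta_x(R\phi)$ is a fixed multiple of $\theta_x(\phi)\circ A^{-1}$, so (\ref{eq:alpha}) gives $\alpha_M(R\phi)_x=\nu(x)\alpha_M(\phi)_x$ for a continuous function $\nu$. Since $R$ commutes with $G_W$, this function is $G_W$-invariant, hence constant.

For (ii), let $\phi=\varphi\otimes\theta$ and $x=(\tau,0)$. Then $\theta_x(\phi)$ is the product of $\theta$ with a theta function on $(\HH\otimes M)_\RR$. The value of the latter at the origin is a multiple of $\sum_v\varphi(v)q^{Q(v)}$. By (\ref{eq:alpha}), the formula holds with $c$ replaced by a nowhere vanishing continuous function of $\tau$. Both sides are $\SL_2(\QQ)$-equivariant of weight $r$, so this function is constant.
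\end{proof}

\subsection{Restriction to special divisors}
Let $\dim M=r$. Define a linear map $\phi\mapsto[\phi]$ on $\omega(V\otimes M)$ by
\[
[\phi_1\otimes\dots\otimes\phi_r]=[\alpha_{M_1}(\phi_1),\dots,\alpha_{M_r}(\phi_r)]\in\CH^r(X\times E^r).
\]
For $u\in V$ with $Q(u)>0$, let $\Gamma_u$ be its stabilizer and $Z_u$ the toroidal compactification of $\Gamma_u\backslash\cD_u$. Let $\iota_u:Z_u\times E^r\to X\times E^r$ be the natural map. We have $\omega(V\otimes M)=\omega(u^\perp\otimes M)\otimes\omega(Ku\otimes M)$, and $\SU(u^\perp)$ acts through the first factor.

\begin{lemma}\label{lem:res}
There is a linear and $\SU(u^\perp)(\QQ)$-equivariant map $\mathrm{res}_u$ on $\omega(u^\perp\otimes M)$ such that
\[
\iota_u^*[\phi'\otimes\theta]=\theta(0)\,\mathrm{res}_u(\phi').
\]
\end{lemma}

\begin{proof}
By multilinearity, it suffices to show the following for a line $M$: if $\theta(0)=0$ and $\alpha=\alpha_M(\phi'\otimes\theta)$, then $f_\alpha$ restricts to zero on $Z_u$.

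At $x\in\cD_u$, the function $\theta_x(\phi'\otimes\theta)$ is the product of $\theta$ with a theta function on $(u^\perp\otimes M)_\RR$, and the tangent space of $\cD_u$ lies in $u^\perp$. So $\alpha|_{\cD_u}=0$ by (\ref{eq:alpha}). Hence the restriction of $f_\alpha$ is a constant $c(\phi')\in E(\CC)\otimes\CC$.

The linear map $c$ is invariant under $\SU(u^\perp)(\QQ)$. By strong approximation it is invariant under $\SU(u^\perp)(\Ab_f)$. Choose an inert prime $p$ at which $u^\perp$ is isotropic. A subgroup $\SL_2(\QQ_p)$ then acts on $\omega(u^\perp\otimes M)$ by a multiple of its Weil representation on $\cS(M\otimes\QQ_p)$. Since $M\otimes\QQ_p$ is anisotropic, a functional on this space that is invariant under upper unipotent matrices is a multiple of evaluation at $0$. That functional is not invariant under the Fourier transform. Therefore $c=0$.
\end{proof}

\section{Formal Fourier--Jacobi series}

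In this section we prove the modularity theorem on which the construction rests. No algebraic cycles are involved. The letters $c$ and $C$ denote positive constants that may change from line to line.

\subsection{Functions that agree on lines}
Let $\BB$ be the unit ball in $\CC^d$, where $d\geq2$.

\begin{lemma}\label{lem:rigid}
Let $\Xi\subset\partial\BB$, let $H:\Xi\to[2,\infty)$ be a function, and let $(f_\xi)_{\xi\in\Xi}$ be holomorphic functions on $\BB$. Suppose that:
\begin{enumerate}[(a)]
\item for $T\geq2$, every point of $\partial\BB$ is within $1/T$ of some $\xi\in\Xi$ with $H(\xi)\leq T^C$;
\item on each compact subset of $\BB$ we have $|f_\xi|\leq\exp(C\log^4H(\xi))$, with $C$ depending on the subset;
\item for $\xi\neq\xi'$, we have $f_\xi=f_{\xi'}$ on the complex line through $\xi$ and $\xi'$.
\end{enumerate}
Then $f_\xi$ does not depend on $\xi$.
\end{lemma}

\begin{proof}
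We first show that the family is locally bounded. Fix $\varrho<1$. Let $\|\cdot\|$ be the supremum on $|x|\leq\varrho$, and put $\gamma(T)=1+\sup_{H(\xi)\leq T}\|f_\xi\|$. Let $T$ be large, $H(\xi)\leq T$ and $N=\lceil\log^5T\rceil$. By (b), the Taylor polynomial $p$ of $f_\xi$ of degree $N$ satisfies $\|f_\xi-p\|\leq1/N$. On the ball of radius $\varrho(1+1/N)$ we have $|p|\leq3\|p\|$, so Cauchy's inequality gives $\|\nabla p\|\leq CN\|p\|$.

Choose $x$ with $|x|\leq\varrho$ and $|p(x)|=\|p\|$. The real line through $\xi$ and $(1-N^{-2})x$ meets $\partial\BB$ in a second point. By (a), there is $\xi'\in\Xi$ within $\varrho N^{-2}$ of that point with $H(\xi')\leq CN^C\leq\sqrt T$. The segment from $\xi$ to $\xi'$ contains a point $x'$ with $|x'|\leq\varrho$ and $|x'-x|\leq2N^{-2}$. By (c),
\[
(1-C/N)\|p\|\leq|p(x')|\leq\|f_{\xi'}\|+1/N .
\]
Hence $\gamma(T)\leq(1+C\log^{-5}T)\,\gamma(\sqrt T)$. Iterating, we see that $\gamma$ is bounded.

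Now let $\xi_j\to\eta\in\partial\BB$. Any limit of a subsequence of $(f_{\xi_j})$ agrees with $f_\xi$ on the line through $\eta$ and $\xi$, for every $\xi\in\Xi\setminus\{\eta\}$. These lines are dense in $\BB$, so the limit is unique. By Montel's theorem, the family therefore extends to a continuous family $(f_\eta)_{\eta\in\partial\BB}$ that satisfies (c).

The last property is preserved by automorphisms of $\BB$. So it remains to show that $g(\eta)=f_\eta(0)$ is constant. By (c), $g$ is a function on $\mathbb P^{d-1}$. For small $\epsilon\in\CC^{d-1}$, put $\eta_\epsilon=(1,\epsilon)/\sqrt{1+|\epsilon|^2}$. The midpoint of $\eta_\epsilon$ and $-\eta_0$ is $(0,\epsilon/2)+O(|\epsilon|^2)$. Applying (c) at this point gives
\[
g(\eta_\epsilon)-g(\eta_0)=\big(d_0f_{-\eta_0}-d_0f_{\eta_\epsilon}\big)(0,\epsilon/2)+O(|\epsilon|^2).
\]
So $g$ is complex differentiable at $\eta_0$. By symmetry it is holomorphic on $\mathbb P^{d-1}$, hence constant.
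\end{proof}

\subsection{Modularity}
Let $M$ be positive definite of dimension $r\geq1$, with an orthogonal basis $f_1,\dots,f_r$, and put $k=r+2$. Let $\pi$ be a representation of $G_M$ in which every vector is fixed by a congruence subgroup.

\begin{theorem}\label{thm:formal}
Let $\Theta:\pi\to\Omega^r_M$ be linear and equivariant. Let
\[
F(\phi)=\sum\nolimits_{m\in\QQ_{\geq0}}F_m(\phi;z)\,q^m\,d\tau\wedge dz
\]
be a formal series that is linear in $\phi\in\pi$ and whose coefficients are entire in $z\in M_\RR$. Suppose that:
\begin{enumerate}[(H1)]
\item $F$ is equivariant for all $\bn(P,s)$, and for all $\bmm(t,A)$ with $A$ diagonal;
\item the series $\sum_mF_m(\phi;0)q^m+q\frac{d}{dq}\Theta(\phi)^\perp$ converges on $\fH$ and is $\SL_2(\QQ)$-equivariant of weight $k$.
\end{enumerate}
Then $F(\phi)$ converges on $\cD_M$, and
\[
\widehat F(\phi)=F(\phi)+\frac{ri}{2\pi}\,\partial\log y\wedge\Theta(\phi)
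\]
is $G_M$-equivariant.
\end{theorem}

\begin{proof}
For $I\subset\{1,\dots,r\}$, let $M_I$ be the span of the $f_j$ with $j\in I$. Write $V_I$, $G_I$ and $\cD_I\subset\cD_M$ for the objects attached to $M_I$. We prove the following statement by induction on $|I|$:
\begin{itemize}
\item[$A(I)$:] $F(\phi)$ converges locally uniformly on $\cD_I$, and the values of $\widehat F(\phi)$ at the points of $\cD_I$ are $G_I$-equivariant.
\end{itemize}
Here the values lie in the canonical bundle of $\cD_M$. On $\fH$, the coefficient of $\widehat F(\phi)$ is the series of (H2) minus the Maass--Shimura derivative $(q\frac{d}{dq}-\frac{r}{4\pi y})\Theta(\phi)^\perp$. Since $\Theta(\phi)^\perp$ has weight $r$, this proves $A(\emptyset)$. Now let $I$ be non-empty. Fix $j\in I$, and put $I'=I\setminus\{j\}$ and $a=Q(f_j)$.

\smallskip\noindent\textit{Step 1.} We show that the formal series $F$ is equivariant for the stabilizer $P_I$ of $\infty$ in $G_I$. By (H1), we need only treat $\SU(M_I)(\QQ)$, and we may assume $|I|\geq2$.

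Choose $f\in\HH$ with $Q(f)=a$, and let $x_0\in\fH$ be the line orthogonal to $f$. By $A(I')$ and $A(\{j\})$, the functional $\phi\mapsto\widehat F(\phi)(x_0)$ is invariant under the rational points of $\SU(Kf\oplus M_{I'})$ and of $\SU(Kf\oplus Kf_j)$. The second group contains the map $f\mapsto f_j$, $f_j\mapsto-f$, which conjugates the first group to $\SU(M_I)$. So the functional is invariant under $\SU(M_I)(\QQ)$.

This group commutes with $\SL_2(\QQ)$, and the orbit $\SL_2(\QQ)x_0$ is dense in $\fH$. Hence $\widehat F(A\phi)=\widehat F(\phi)$ on $\fH$ for $A\in\SU(M_I)(\QQ)$. Since $\partial\log y\wedge\Theta$ is equivariant for $A$, we get $F_m(A\phi;0)=F_m(\phi;0)$. Equivariance for the $\bn(P,s)$ extends this to all $z\in M$, and continuity extends it to all $z$.

\smallskip\noindent\textit{Step 2.} We set up some estimates. Fix $\phi$ and a congruence subgroup $\Gamma'\subset G_I$ that fixes it. Choose a finite union of cosets $\cG=\bigcup_i\Gamma'g_i$, with $g_1=1$, such that $\cG\infty$ is the set of all cusps of $\cD_I$. Put
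\[
\mu(m)=\sup_{g\in\cG,\ z\in M_{I,\RR}}|F_m(g^{-1}\phi;z)|\,e^{-2\pi bmQ(z)},\qquad\beta(m)=1+\max_{m'\leq m}\mu(m').
\]
By (H1), the functions in the supremum are periodic in $z$, and the $m$ with $\mu(m)\neq0$ have bounded denominators. So $\beta(m)$ is finite.

For an isotropic vector $\xi$, put $y_\xi(x)=-bQ(x)/|\delta h(x,\xi)|^2$. Then $y_{ge_1}(x)=y(g^{-1}x)$ and $y_{t\xi}=|t|^{-2}y_\xi$. Put $\hgt(x)=1+\max_{g\in\cG}y(g^{-1}x)$. We use the following standard facts from reduction theory.
\begin{enumerate}[(R1)]
\item The non-zero isotropic vectors of a given lattice in $V_I$ have the form $t\,ge_1$ with $g\in\cG$ and $|t|\geq c$.
\item For $g\in\cG$ and $x\in\cD_I$, we have $y(x)\leq\hgt(gx)\leq C(y(x)+y(x)^{-1})$.
\item Every $x\in\cD_I$ satisfies $y_\xi(x)\geq c$ for some isotropic $\xi$ in a fixed lattice. The same holds for $\cD_{I'}$.
\end{enumerate}
Let $|\cdot|$ denote invariant norms of forms on $\cD_M$, normalized so that $|d\tau\wedge dz|=y^{k/2}$. The norm of $\partial\log y$ is constant. By (R1), (R3) and the expansions of $\Theta(\phi)$ at the cusps, $|\Theta(\phi)|\leq C\hgt^{k/2}$ on $\cD_I$.

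\smallskip\noindent\textit{Step 3.} We bound the coefficients along rational hyperplanes. Let $p$ be a prime and $P\in p^{-1}\cO$. Put $\mathbf k=g_i\bn(Pf_j,0)$ and $Y=\mathbf k\cD_{I'}$. All constants below are independent of $p$ and $P$.

By $A(I')$, the section $\widehat F_Y=\mathbf k\widehat F(\mathbf k^{-1}\phi)$ is defined on $Y$. If $g\infty$ is a cusp of $Y$, then $g\in\mathbf kG_{I'}P_I$. So by $A(I')$ and Step 1, the series $g\widehat F(g^{-1}\phi)$ converges to $\widehat F_Y$ on $Y$. In particular $|\widehat F_Y|=O(\hgt^{k/2})$ at each cusp of $Y$. As $\widehat F_Y$ is invariant under a congruence subgroup, the number
\[
\|Y\|=1+\sup\nolimits_Y|\widehat F_Y|\,\hgt^{-k/2}
\]
is finite. Let $g\in\cG$ with $g\infty$ a cusp of $Y$, and let $(\tau,z)\in g^{-1}Y$. We compute the Fourier coefficient by an integral at height $y=1/m$. By (R2), this gives
\begin{equation}\label{eq:hecke}
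|F_m(g^{-1}\phi;z)|\,e^{-2\pi bmQ(z)}\leq Cm^k\|Y\|\qquad(m\geq1).
\end{equation}

We claim that every $x\in Y$ has $y(g^{-1}x)\geq c/p^2$ for some such $g$. Apply (R3) to $\bmm(p,1)\mathbf k^{-1}x\in\cD_{I'}$, and let $(\xi_1,\xi_0,\xi_2)\in Ke_1\oplus M_{I'}\oplus Ke_2$ be the resulting vector. Then $\xi=(\xi_1,p\xi_0,p^2\xi_2)$ is isotropic and $y_{\mathbf k\xi}(x)\geq c/p^2$. Moreover
\[
\bn(Pf_j,0)\xi=\big(\xi_1+\tfrac\delta2a|pP|^2\xi_2,\ p\xi_0+p^2P\xi_2f_j,\ p^2\xi_2\big)
\]
lies in a lattice that does not depend on $p$ or $P$. The claim follows from (R1).

Evaluate $\widehat F_Y$ at $x$ by its expansion at this cusp. Use the definition of $\beta$ for $m\leq m_p:=C_1p^2\log p$, and use (\ref{eq:hecke}) for $m>m_p$. We obtain
\[
\|Y\|\leq Cm_p\,\beta(m_p)+C\|Y\|\sum\nolimits_{m>m_p}m^ke^{-cm/p^2}.
\]
If $C_1$ is large, the last term is at most $\frac12\|Y\|$. Hence $\|Y\|\leq Cm_p\,\beta(m_p)$. Applying (\ref{eq:hecke}) again, we find that for $m\geq2m_p$,
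\begin{equation}\label{eq:sample}
|F_m(g_i^{-1}\phi;z)|\,e^{-2\pi bmQ(z)}\leq Cm^{k+1}\beta(m/2)\qquad\text{whenever }z_j\in p^{-1}\cO .
\end{equation}

\smallskip\noindent\textit{Step 4.} We interpolate between these hyperplanes. Let $m$ be large, and suppose that $\mu(m)$ is attained at $(g_i,z^0)$. With $z=z^0+\zeta f_j/\sqrt m$, put
\[
\Phi(\zeta)=F_m(g_i^{-1}\phi;z)\exp\big(-2\pi bmQ(z^0)-4\pi b\sqrt m\,h(\zeta f_j,z^0)\big).
\]
This function is entire, and $|\Phi(\zeta)|$ is $e^{2\pi ab|\zeta|^2}$ times the left side of (\ref{eq:sample}). So $|\Phi(0)|=\mu(m)$ and $|\Phi(\zeta)|\leq\mu(m)e^{2\pi ab|\zeta|^2}$.

Let $N=\sqrt m/\log m$. Every prime $p\in[N/2,N]$ has $2m_p\leq m$. For each such $p$, choose $P_p\in p^{-1}\cO\setminus\cO$ within $C/N$ of $z^0_j$. These points are distinct, so their mutual distances are at least $N^{-2}$. The corresponding values $\zeta_p$ satisfy $|\zeta_p|\leq R:=C\log m$ and $|\zeta_p-\zeta_{p'}|\geq m^{-1/2}$.

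Keep $l=\lceil C_2R^2\rceil$ of these primes, and let $\Phi_0$ be the Lagrange interpolation polynomial of $\Phi$ at the points $\zeta_p$. Then
\[
\Phi(0)-\Phi_0(0)=\frac1{2\pi i}\oint_{|\zeta|=3R}\frac{\Phi(\zeta)}{\zeta}\prod_p\frac{-\zeta_p}{\zeta-\zeta_p}\,d\zeta .
\]
This has absolute value at most $2^{-l}e^{18\pi abR^2}\mu(m)$, which is at most $\frac12\mu(m)$ if $C_2$ is large. On the other hand, Lagrange's formula and (\ref{eq:sample}) give
\[
|\Phi_0(0)|\leq l\,(R\sqrt m)^{l}\,e^{2\pi abR^2}\,Cm^{k+1}\beta(m/2).
\]
Hence $\beta(m)\leq\exp(C\log^3m)\,\beta(m/2)$ for large $m$, and therefore
\begin{equation}\label{eq:growth}
\beta(m)\leq\exp(C\log^4(m+2)).
\end{equation}
In particular, $F(\phi)$ converges locally uniformly on $\cD_I$.

\smallskip\noindent\textit{Step 5.} We prove equivariance. For a cusp $\xi=g\infty$ of $\cD_I$, put $\widehat F_\xi=g\widehat F(g^{-1}\phi)$. By Step 1, this depends only on $\xi$. Any two distinct cusps $\xi,\xi'$ are cusps of a curve $g\fH$, and $\widehat F_\xi=\widehat F_{\xi'}$ on that curve by $A(\emptyset)$. The form $\partial\log(y_{ge_1}/y)$ is holomorphic and $\Theta$ is equivariant, so the differences $\widehat F_\xi-\widehat F_\infty$ are holomorphic.

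Identify $\cD_I$ projectively with the unit ball and trivialize the canonical bundle. The differences become functions $f_\xi$ that satisfy condition (c) of Lemma~\ref{lem:rigid}. Fix a Euclidean norm on $V_{I,\RR}$, and put
\[
H(\xi)=2+\min\{\|ge_1\|:g\in\cG,\ g\infty=\xi\}.
\]
Condition (a) follows from (R1), applied to integral multiples of the vectors $\bn(P,s)e_2$. For $x$ in a compact set and $g\in\cG$, we have $y(g^{-1}x)\asymp\|ge_1\|^{-2}\leq C$. Together with (\ref{eq:growth}), this gives condition (b). By the lemma, $f_\xi=f_\infty=0$ for all $\xi$. This proves $A(I)$.
\end{proof}

Let $\Omega=-i\partial\bar\partial\log y$ be the invariant K\"ahler form. For $\eta_1,\eta_2\in\Omega_M^r$, let $(\eta_1,\eta_2)$ be the integral of $i^{r^2}\Omega\wedge\eta_1\wedge\bar\eta_2$ over a congruence quotient of $\cD_M$, divided by the volume. This is a positive definite hermitian form.

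\begin{corollary}\label{cor:stokes}
In the situation of Theorem \ref{thm:formal}, let $\eta\in\Omega^r_M$. If $\eta$ is cuspidal, or if $F_0$ vanishes identically on $\pi$, then $(\Theta(\phi),\eta)=0$ for all $\phi$.
\end{corollary}

\begin{proof}
We have $d(\widehat F(\phi)\wedge\bar\eta)=\frac{r}{2\pi}\,\Omega\wedge\Theta(\phi)\wedge\bar\eta$. Apply Stokes' theorem on a neat quotient, truncated at $y=T$ in a chart at each cusp. Each boundary piece is parametrized by $(\operatorname{Re}\tau,z)$ in a fixed compact set. In these coordinates $\partial\log y=O(1/T)$. Hence, as $T\to\infty$, the form $\widehat F(g\phi)$ tends to $F_0(g\phi)\,d\tau\wedge dz$, and $g\eta$ tends to $(g\eta)^\perp(\infty)\,dz$. Under either hypothesis the boundary integrals tend to zero.
\end{proof}

\section{Parametrization}

In this section we parametrize motivic residues by Schwartz functions and cusp forms, and we then deduce the main results.

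\subsection{The generating series}\label{sec:series}
Let $M$ be any positive definite space of dimension $r$, with an orthogonal basis, and put $V'=V_M$. The groups $G$ and $G_M$ act on
\[
\omega=\omega(V\otimes V')=\cS(V)\otimes\omega(V\otimes M),
\]
and their actions commute. The letter $J$ always refers to the cusp $\infty$ of $V$. By its uniqueness property, the map $J:\omega\to\omega(W\otimes V')=\cS(W)\otimes\omega(W\otimes M)$ is given, up to a scalar, by
\begin{equation}\label{eq:J}
(J\phi)(w)=\int J\big(\phi(w+xe_1)\big)\,dx .
\end{equation}
It is $G_M$-equivariant. Exchanging the roles of $W$ and $M$ in \S\ref{sec:theta} gives a map $\alpha_W:\omega(W\otimes V')\to\Omega_M^r$. For $\phi\in\omega$ and $g\in G$, put
\[
\bTh(\phi)(g)=\alpha_W(J(g\phi))\in\Omega^r_M .
\]
Define linear maps $\cZ_m,\cZ_m^*:\omega\to\CH^n(X\times E^r)$ for $m>0$ by
\[
\cZ_m(\varphi\otimes\phi_0)=\bar Z(m,\varphi)\cdot[\phi_0],\qquad\cZ^*_m(\varphi\otimes\phi_0)=Z(m,\varphi)^*\cdot[\phi_0].
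\]
For $m=0$, put $\cZ_0(\phi)=\cZ^*_0(\phi)=-\lambda\cdot[\phi(0)]$.

\begin{lemma}\label{lem:shadow}
We have $\bTh(\phi)\in\cI\otimes\Omega^r_M$. For a constant $c_0\neq0$,
\[
\sum\nolimits_m\big(\cZ^*_m(\phi)-\cZ_m(\phi)\big)q^m=c_0\,\Gys\Big(q\frac{d}{dq}\bTh(\phi)^\perp\Big).
\]
\end{lemma}

\begin{proof}
Let $\phi=\varphi\otimes\phi_0$. By Lemmas \ref{lem:bd} and \ref{lem:alpha}(ii), the $m$-th coefficient on the left is $\Gys(e)$, where $e\in\cI$ is a fixed non-zero multiple of
\begin{equation}\label{eq:coeff}
g\mapsto m\,\vartheta(J(g\phi_0))\sum\nolimits_{Q(w)=m}\int(g\varphi)(w+xe_1)\,dx .
\end{equation}
Now apply Lemma \ref{lem:alpha}(ii) to $\alpha_W$, and use (\ref{eq:J}) and the symmetry of $\vartheta$. This shows that (\ref{eq:coeff}) is also a fixed non-zero multiple of the $m$-th coefficient of $q\frac d{dq}\bTh(\phi)(g)^\perp$.

It remains to check (\ref{eq:I}) for $\bTh(\phi)$. By (\ref{eq:mixed}) and Lemma \ref{lem:alpha}(i), left translation by $\bn(P,s)\bmm(t,A)$ multiplies $\bTh(\phi)$ by a scalar that does not depend on $\phi$. The functions (\ref{eq:coeff}) lie in $\cI$ and are not all zero, so this scalar is $\bar t^{\,-(n+1)}$.
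\end{proof}

\begin{definition}
For $\phi\in\omega$ and $\eta\in\Omega^r_M$, put $e(\phi,\eta)=(\bTh(\phi),\eta)\in\cI$.
\end{definition}

The map $\phi\mapsto e(\phi,\eta)$ is $G$-equivariant. It plays the role of the parametrization by Schwartz functions in \cite{Sh}.

\begin{theorem}\label{thm:key}
If $\eta$ is cuspidal, then $e(\phi,\eta)$ is motivic. For arbitrary $\eta$, we have $\Gys(e(\phi,\eta))=\lambda\cdot[\phi_0]$ for some $\phi_0\in\omega(V\otimes M)$.
\end{theorem}

\begin{proof}
Let $\ell$ be a linear functional on the direct limit of the groups $\CH^n(X\times E^r)$. Put $\Theta=c_0\,((\ell\circ\Gys)\otimes1)\circ\bTh$. This is a $G_M$-equivariant map $\omega\to\Omega^r_M$. For $P\in M$, put
\[
F_m(\phi;P)=e^{2\pi bmQ(P)}\,\ell\big(\cZ_m(\bn(P,0)^{-1}\phi)\big),
\]
where now $\bn(P,s)\in G_M$. We verify the hypotheses of Theorem \ref{thm:formal} for $\pi=\omega$.

First, $F_m(\phi;\cdot)$ extends to an entire function. For $m=0$ it is constant. Let $m>0$, and let $\Gamma\subset G$ fix $\phi$. Then $\Gamma$ fixes every $\phi_1=\bn(P,0)^{-1}\phi$. By the projection formula,
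\[
\cZ_m(\phi_1)=\sum\nolimits_{u}\iota_{u*}\iota_u^*[\phi_1(u)],
\]
where $u$ runs over the finitely many $\Gamma$-orbits of vectors of norm $m$ in the support of $\phi$. Here $\iota_u^*[\phi_1(u)]$ is $\Gamma_u$-invariant, so it descends to $Z_u\times E^r$. Write $\phi(u)=\sum_i\phi'_i\otimes\theta_i$ with the $\theta_i\in\omega(Ku\otimes M)$ linearly independent. The $\phi_i'$ are then $\Gamma_u$-invariant. By (\ref{eq:mixed}), (\ref{eq:fock}) and Lemma \ref{lem:res},
\[
\iota_u^*[\phi_1(u)]=e^{-2\pi bmQ(P)}\sum\nolimits_i\theta_i(u\otimes P)\,\mathrm{res}_u(\phi'_i).
\]
So $F_m(\phi;P)$ is a finite linear combination of the entire functions $\theta_i(u\otimes P)$.

Next we check (H1). By (\ref{eq:mixed}), the value of $F_m(\phi;z)q^m$ at $\bn(P,s)(\tau,0)$ is $\ell(\cZ_m(\bn(P,s)^{-1}\phi))\,\be(m\tau)$. This gives equivariance for the $\bn(P,s)$ at all $z\in M$, hence everywhere. Let $\bmm=\bmm(t,A)\in G_M$ with $A$ diagonal, and let $R$ be as in (\ref{eq:mixed}). Lemma \ref{lem:alpha}(i), applied to each line $M_j$, gives a constant $\nu$ with $[R\phi_0]=\nu[\phi_0]$ and $\vartheta(JR\phi_0)=\nu\,\vartheta(J\phi_0)$. The first identity gives
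\[
F_m(\bmm^{-1}\phi;0)=\nu\,F_{m/|t|^2}(\phi;0).
\]
The second, together with (\ref{eq:J}) and Lemma \ref{lem:alpha}(ii), gives
\[
\alpha_W(J\bmm^{-1}\phi)^\perp(\tau)=\nu\,|t|^{-2}\,\alpha_W(J\phi)^\perp(|t|^2\tau).
\]
Since $\alpha_W\circ J$ is equivariant, $\nu|t|^{-2}=\bar t^{\,r}\det A$. So $\nu$ is the Jacobian of $\bmm$. This proves equivariance for $\bmm$ at $z=0$, and equivariance for the $\bn(P,s)$ extends it to all $z$.

Finally, by Lemma \ref{lem:shadow} the series in (H2) is $\sum_m\ell(\cZ_m^*(\phi))q^m$. So (H2) follows from Theorem \ref{thm:bor}.

We have $(\Theta(\phi),\eta)=c_0\,\ell(\Gys(e(\phi,\eta)))$. If $\eta$ is cuspidal, this vanishes for every $\ell$ by Corollary \ref{cor:stokes}, and Lemma \ref{lem:mot} gives the first claim. For arbitrary $\eta$, it vanishes for every $\ell$ that kills all the classes $\lambda\cdot[\phi_0]$. This gives the second claim.
\end{proof}

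\subsection{Theta lifts}
Fix a conjugate self-dual tempered pair $(\chi,\sigma)$. Since $\chi|_{\Ab^\times}=\epsilon_K^{\dim V'}=\epsilon_K^{\dim M}$, we may use $\chi$ as the splitting character \cite{Ku} for the actions of $\UU(V)$ and $\UU(W)$ on our Weil representations. We fix any splitting character for $\UU(V')$ and $\UU(M)$. For finite adelic $t$ and $A$, with no condition on the determinant, we then have
\begin{equation}\label{eq:kudla}
J(\bmm(t,A)\phi)=\chi(t)\,|t|_K^{(n+1)/2}A\,J\phi\qquad(\phi\in\omega).
\end{equation}

For $\phi\in\omega(W\otimes V')$, the function $(A,g')\mapsto\alpha_W((A,g')\phi)$ on $\UU(W)(\Ab_f)\times\UU(V')(\Ab_f)$ is the classical form of the theta kernel for this dual pair, with a fixed non-zero archimedean Schwartz form. Comparing (\ref{eq:kudla}) with Lemma \ref{lem:shadow}, we see that it is left invariant under $\UU(W)(\QQ)$. Hence the archimedean form is fixed by $\UU(W)(\RR)$. By Lemma \ref{lem:alpha}(ii), the boundary values of this kernel are given by the theta kernel for $\UU(W)\times\UU(M)$. In particular, the trivial representation $\sigma_\infty$ has non-zero theta lifts to $M_\RR$ and to $V'_\RR$.

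We use the following known results. Here $\theta_U$ denotes the local theta lift to the unitary group of $U$.
\begin{enumerate}[(T1)]
\item Howe duality holds at every prime \cite{GT,Mi}.
\item For each $p$ there is exactly one $r$-dimensional hermitian space $M^\sigma_p$ over $K\otimes\QQ_p$ to which $\sigma_p$ has a non-zero lift. These spaces are the localizations of a positive definite space over $K$ if and only if $\varepsilon(\chi,\sigma)=+1$ \cite{HKS,GI1,Pa}.
\item If $p$ is inert and all the data are unramified at $p$, the tempered representation $\sigma_p$ has a non-zero lift to both spaces of dimension $r+2$ \cite{SZ}, \cite[Theorem 4.1]{AG}.
\item If $M_p\cong M_p^\sigma$, then $\theta_{V'}(\sigma_p)\neq0$. Moreover $\theta_V(\theta_{V'}(\sigma_p))$, if non-zero, has the same $L$-parameter as the Langlands quotient of $I_p$ \cite[Theorem 4.3]{AG}, \cite[Theorem 4.4]{GI2}, \cite{Mi}.
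\item The global lift of $\sigma$ to $\UU(M)$ vanishes if $L(\frac12,\chi,\sigma)=0$ \cite{Ya}, or if some local lift vanishes.
\item The global lift of $\sigma$ to $\UU(V')$ is non-zero if all its local lifts are non-zero.
\end{enumerate}
Statement (T6) is clear if the lift to $\UU(M)$ is non-zero, and for $r=1$ it is the stable range. Otherwise it follows from the Rallis inner product formula \cite{GQT}. Indeed, $L(\frac32,\chi,\sigma)\neq0$ because $\sigma$ is tempered, the $p$-adic zeta integrals are non-zero when the local lifts are, and the archimedean zeta integral is the projection to the invariants of a compact group.

\begin{proposition}\label{prop:span}
Suppose that $\theta_{V'}(\sigma_p)\neq0$ for all $p$. There are non-zero subrepresentations $I_{M,p}\subset I_p$, with $I_{M,p}=I_p$ whenever $M_p\cong M^\sigma_p$, such that every element of $\bigotimes_pI_{M,p}$ is a finite sum of elements $e(\phi,\eta)$. If the global lift of $\sigma$ to $\UU(M)$ vanishes, the forms $\eta$ can be taken cuspidal.
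\end{proposition}

\begin{proof}
Let $\mathcal A$ be the space of automorphic forms on $\UU(W)$ that are trivial at infinity. Let $\mathcal H$ be the space of holomorphic $r$-forms on the adelic Shimura variety of $\UU(V')$. Both are unitary and admissible. The theta kernel is an equivariant map $\omega(W\otimes V')\to\mathcal A\otimes\mathcal H$.

Put $\pi'=\bigotimes_p\theta_{V'}(\sigma_p)$. By (T1) and (T6), each copy of $\sigma$ in $\mathcal A$ lifts to a copy of $\pi'$ in $\mathcal H$. The lifts of constituents not isomorphic to $\sigma$ are orthogonal to these. So we can choose a copy of $\pi'$, in the span of the lifts of the copies of $\sigma$, such that the Petersson product of the kernel with it is a non-zero equivariant map
\[
\mathrm{pr}:\omega(W\otimes V')\otimes\overline{\pi'}\to\sigma .
\]
If the lift of $\sigma$ to $\UU(M)$ vanishes, then so does the lift of every copy of $\sigma$ \cite{Ya}, and $\pi'$ consists of cuspidal forms.

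By (\ref{eq:kudla}), the function $g\mapsto\mathrm{pr}(J(g\phi)\otimes\bar\eta)$ lies in $I(\chi,\sigma)$ for $\phi\in\omega$ and $\eta\in\pi'$. The Petersson product on $\mathcal H$ is a finite sum over connected components. So this function is a finite sum of elements $e(g_i'\phi,\eta_i)$, where the $\eta_i$ are multiples of the components of $\eta$. By (T1), the map $\mathrm{pr}$ is a tensor product of local maps. Hence these functions span a space $\bigotimes_pI_{M,p}$, where $I_{M,p}\subset I_p$ is a non-zero quotient of the big theta lift of $\pi'_p$ to $\UU(V)$.

By (T1), $I_{M,p}$ has the irreducible quotient $\theta_V(\pi'_p)$. Suppose that $M_p\cong M_p^\sigma$. Since $\sigma_p$ is tempered, $I_p$ is a standard module. Its Langlands quotient occurs once, and no other constituent has the same $L$-parameter. By (T4), $I_{M,p}$ is therefore not contained in the unique maximal subrepresentation of $I_p$. So $I_{M,p}=I_p$.
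\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm:main}
Let $(\chi,\sigma)$ be conjugate self-dual and tempered.
\begin{enumerate}[(i)]
\item If $\varepsilon(\chi,\sigma)=+1$ and $L(\frac12,\chi,\sigma)=0$, then $\Gys$ vanishes on $I(\chi,\sigma)$.
\item Let $\Sigma$ be a non-empty finite set of inert primes at which all the data are unramified, with $(-1)^{|\Sigma|}=\varepsilon(\chi,\sigma)$. Then $\Gys$ vanishes on $\bigotimes_{p\in\Sigma}I^0_p\otimes\bigotimes_{p\notin\Sigma}I_p$ for some non-zero subrepresentations $I_p^0\subset I_p$.
\item If $n=2$ and $\varepsilon(\chi,\sigma)=+1$, then $\Gys(e)=0$ for every $e\in I(\chi,\sigma)$ that is the residue of a modular form.
\end{enumerate}
\end{theorem}

By Lemma \ref{lem:mot}, this implies Theorems \ref{thmA} and \ref{thmB}.

\begin{proof}
(i) By (T2), there is a positive definite $M$ with $M_p\cong M_p^\sigma$ for all $p$. By (T5), the lift of $\sigma$ to $\UU(M)$ vanishes. By (T4) and Proposition \ref{prop:span}, $I(\chi,\sigma)$ lies in the span of the $e(\phi,\eta)$ with $\eta$ cuspidal. Now apply Theorem \ref{thm:key}.

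(ii) By (T2) and the parity of $|\Sigma|$, there is a positive definite $M$ with $M_p\not\cong M_p^\sigma$ exactly for $p\in\Sigma$. Since $\Sigma$ is non-empty, the lift of $\sigma$ to $\UU(M)$ vanishes. By (T3) and (T4), the local lifts to $V'$ are all non-zero. Apply Proposition \ref{prop:span} and Theorem \ref{thm:key}, with $I_p^0=I_{M,p}$.

(iii) Choose $M$ as in (i). By Proposition \ref{prop:span} and Theorem \ref{thm:key}, at some level we have $\Gys(e)=\lambda\cdot[\alpha]$ with $\alpha\in H_E$. Since $e$ is the residue of a modular form, $\Gys(e)$ is homologically trivial. Hence $\lambda\cup\alpha=0$ in $\mathrm{H}^3(X,\CC)$. But $\lambda$ is big, so $\int_X\lambda\cup i\alpha\cup\bar\alpha>0$ unless $\alpha=0$. Therefore $\Gys(e)=0$.
\end{proof}

\begin{remark}
The class $\Gys(e)$ is a correspondence from $E^r$ to $X$. Its vanishing says in particular that it acts trivially on zero-cycles, as the generalized Bloch conjecture predicts. The cycles $[e_\kappa]$ are complex linear combinations of cycles defined over $\overline\QQ$, so the motivic classes can be chosen over $\overline\QQ$ as well.
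\end{remark}

\begin{remark}
By (\ref{eq:kudla}), every $e(\phi,\eta)$ lies in the conjugate self-dual part of $\cI$. The remaining characters therefore need a source of rational equivalences other than special divisors.
\end{remark}

\end{document}
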